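\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\spa}[1]{\langle{#1}\rangle}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{problem}[proposition]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[Plurisubharmonic functions of sublogarithmic growth]{Plurisubharmonic functions of sublogarithmic growth on K\"ahler manifolds with positive Ricci curvature}
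\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we give a negative answer to Ni's question whether a plurisubharmonic function of sublogarithmic growth on a complete K\"ahler manifold with nonnegative Ricci curvature must be constant. For every $\theta>0$ and all large $n$, we construct a complete K\"ahler metric on $\C^n$ with positive Ricci curvature for which a nonconstant smooth plurisubharmonic function grows no faster than $(\log r)^\theta$. The metric is obtained by prescribing the transformations between holomorphic coordinates at successive scales. In the opposite direction, we prove that on a complete K\"ahler surface with nonnegative Ricci curvature, a nonconstant plurisubharmonic function grows at least like a universal power of $\log r$. In particular, it is not bounded above.
\end{abstract}

\maketitle

\section{introduction}

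By the theorems of Yau and Cheng-Yau, a harmonic function of sublinear growth on a complete manifold with nonnegative Ricci curvature is constant \cite{Yau75,CY75}. Thus the critical growth for harmonic functions is never slower than in Euclidean space. For plurisubharmonic functions on $\C^n$, the critical growth is logarithmic. In 1998, Ni asked whether this also persists (\cite{Ni98}; see the introduction of \cite{NT03a}):
\begin{quote}
\emph{On a complete open K\"ahler manifold with nonnegative Ricci curvature, is every plurisubharmonic function $u$ with $\sup_{B_r(p)}u=o(\log r)$ constant?}
\end{quote}
Ni proved that such a function, if smooth, satisfies $(\ddb u)^n=0$, where $n$ is the complex dimension. Affirmative answers were later obtained under other curvature conditions.

\begin{theorem}\cite{NT03b,Liu16,NN20}\label{Known}
Let $M$ be a complete open K\"ahler manifold. Continuous plurisubharmonic functions of sublogarithmic growth on $M$ are constant in each of the following cases,
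\begin{enumerate}
\item (Ni-Tam \cite{NT03b}) The bisectional curvature is nonnegative.
\item (Liu \cite{Liu16}) The holomorphic sectional curvature is nonnegative.
\item (Ni-Niu \cite{NN20}) The Ricci curvature and the orthogonal bisectional curvature are nonnegative.
\end{enumerate}
\end{theorem}

This Liouville property is one of the main tools behind the gap theorems in \cite{NT03b,NN20}. To our knowledge, the original question has remained open. Our main result shows that the answer is no, even when the Ricci curvature is positive and the underlying complex manifold is $\C^n$.

\begin{theorem}\label{MainThm}
For any $\theta\in(0,1)$, there is an integer $n(\theta)$ with the following property. For every $n\ge n(\theta)$, there exist a complete K\"ahler metric on $\C^n$ with positive Ricci curvature, a nonconstant smooth plurisubharmonic function $u$ on $\C^n$, and a constant $C$, such that
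$$0\le u(x)\le C\big(\log(2+d(0,x))\big)^{\theta}\quad\text{for all }x\in\C^n.$$
\end{theorem}

Consequently, replacing $\log r$ in Ni's question by a smaller power of $\log r$ does not give a statement valid in all dimensions.

In work on the finite generation of fundamental groups, Huang \cite{Hua23} follows almost splitting maps on the universal cover through the scales by the transformation theorem (\cite{CJN21,HH22}, Theorem \ref{TransThm} below), and counts a definite change at each of many well separated scales. The transformation theorem says that, if the geometry is stable, good coordinates at different scales differ by a \emph{linear} map. This already gives the following case of Ni's question. It can also be extracted from the work of Liu-Sz\'ekelyhidi \cite{LS22}, and we record it because its proof shows what a counterexample has to do.

\begin{proposition}\label{AlmostMax}
For each $n$ there is $\delta(n)>0$ such that Ni's question has an affirmative answer whenever the universal cover satisfies $\vol(B_r(\tilde p))\ge(1-\delta(n))\vol(B_r(0^{2n}))$ for all $r>0$.
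\end{proposition}

In our construction, the transformations between scales are prescribed first, they are allowed to be nonlinear, and a metric is then built from them.

\begin{definition}\label{DefSeq}
Let $0<a<b<1$. A sequence $F_0,F_1,\ldots$ of holomorphic automorphisms of $\C^d$ fixing $0$ is called an \emph{$(a,b)$-transformation sequence}, if
$$a|z|\le|F_{j+1}\circ F_j^{-1}(z)|\le b|z|\quad\text{for all }j\ge0\text{ and }|z|\le1.$$
We put $\Omega_j:=\{|F_j|<1\}$, and call the increasing union $\Omega:=\bigcup_j\Omega_j$ its \emph{basin}.
\end{definition}

This is the usual condition of uniform attraction in non-autonomous complex dynamics; see \cite{FS04}.

\begin{theorem}\label{Realization}
There is an integer $m_0=m_0(d,a,b)$ with the following property. Let $\Omega$ be the basin of an $(a,b)$-transformation sequence in $\C^d$, and let $m\ge m_0$. Then $\C^m\times\Omega$ carries a complete K\"ahler metric with positive Ricci curvature such that, for some constant $C$,
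$$B_r(0)\subset\C^m\times\Omega_j\quad\text{whenever }j\ge C\log(2+r).$$
\end{theorem}

The functions in Theorem \ref{MainThm} are unbounded. Our last result shows that in complex dimension two, a power of $\log r$ is always a lower bound for the growth. Nothing is assumed about the volume growth or the rest of the curvature tensor.

\begin{theorem}\label{Surface}
There is a universal constant $\theta_0>0$ with the following property. If $u$ is a nonconstant plurisubharmonic function on a complete K\"ahler surface with nonnegative Ricci curvature, then
$$\liminf_{r\to\infty}\frac{\sup_{B_r(p)}u}{(\log r)^{\theta_0}}>0.$$
In particular, on such a surface every plurisubharmonic function which is bounded above is constant.
\end{theorem}

\begin{problem}
We do not know the least dimension in which Ni's question has a negative answer. We also do not know whether Theorem \ref{Surface} holds in dimensions $n\ge3$. By Theorem \ref{MainThm}, the exponent would have to tend to $0$ as $n\to\infty$.
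\end{problem}

Let us explain how Theorem \ref{MainThm} comes about. In Proposition \ref{AlmostMax}, one applies Hadamard's three circles theorem in the coordinates of a very large scale, and a linear transformation carries the conclusion to the unit scale without loss. A quadratic transformation behaves differently. If a coordinate $z$ is replaced by $z'=z^2+w$, then $\log|z|$ is continued by $\frac12\log|z'|$, which grows only half as fast as the logarithm of a coordinate. We insert one quadratic transformation at each of infinitely many separated scales, and use linear ones in between. After $k$ such scales, the slope of our function against $\log r$ has order $2^{-k}$. Theorem \ref{Realization} turns this sequence into a metric.

Several ingredients are borrowed. The metric is a momentum construction in the tradition of Calabi \cite{Cal79}. Gaining Ricci curvature from a factor of large dimension is a familiar Riemannian device, used for instance by Wei \cite{Wei88}. The function $u$ is a convex function of the Green function of a H\'enon map \cite{BS91}, and the halving of slopes also underlies Forn{\ae}ss's Short $\C^2$ \cite{For04}. Theorem \ref{Surface} rests on a uniform version of Skoda's integrability theorem \cite{Sko72}, which we prove with a weight of Donnelly-Fefferman type \cite{DF83}.

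Theorems \ref{MainThm} and \ref{Realization} are proved in Section \ref{ProofMain}, and Theorem \ref{Surface} in Section \ref{ProofSurface}. Proposition \ref{AlmostMax}, on which they do not depend, is proved in the appendix.

\section{Preliminary}

All manifolds are connected. We identify real $(1,1)$-forms with Hermitian forms. Thus $\ddb f$ is the Levi form of $f$, the Ricci form of a K\"ahler metric $\omega$ is $-\ddb\log\det\omega$, and $\alpha\bar\alpha\ge0$ for a $(1,0)$-form $\alpha$. The letters $c,C$ denote positive constants which may change at each occurrence.

We first recall the regularized maximum.

\begin{lemma}\cite[Chapter I, Lemma 5.18]{Dem}\label{RegMax}
For $\eta=(\eta_1,\ldots,\eta_k)$ with $\eta_i>0$, there is a smooth convex function $\mathrm M_\eta$ on $\R^k$, nondecreasing in each variable, such that
\begin{enumerate}
\item $\max_it_i\le\mathrm M_\eta(t)\le\max_i(t_i+\eta_i)$,
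\item $\sum_i\partial\mathrm M_\eta/\partial t_i=1$, and $\mathrm M_{c\eta}(ct)=c\,\mathrm M_\eta(t)$ for $c>0$,
\item if $t_i+\eta_i\le t_j-\eta_j$ for some $j\ne i$, then the pair $(t_i,\eta_i)$ can be omitted without changing the value.
\end{enumerate}
\end{lemma}

For Theorem \ref{Surface} we use the following approximation theorem.

\begin{theorem}\cite{BK07}\label{Approx}
Let $u$ be a bounded plurisubharmonic function on a Hermitian manifold with metric $\omega$. On any relatively compact open subset, $u$ is the decreasing limit of smooth functions $u_i$ with $\ddb u_i\ge-\epsilon_i\omega$, where $\epsilon_i\to0$.
\end{theorem}

We also use three standard estimates.

\begin{lemma}\label{Standard}
On a complete manifold of real dimension $N$ with nonnegative Ricci curvature, the following hold with $C=C(N)$.
\begin{enumerate}
\item (\cite{SC92}) If $h\ge0$ is superharmonic on $B_{2r}(p)$, then its mean over $B_r(p)$ is at most $C\inf_{B_r(p)}h$.
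\item (\cite{LY86}) The heat semigroup satisfies $|P_sh|(x)\le C\,\vol(B_{\sqrt s}(x))^{-1/2}\|h\|_{L^2}$.
\item (\cite{CC96}, applied to a covering by balls of radius $s/10$) For $0<s<r$, there is a smooth cutoff function $\eta$ supported in $B_{r+s}(p)$, equal to $1$ on $B_r(p)$, with $|\nabla\eta|^2+|\Delta\eta|\le Cs^{-2}$.
\end{enumerate}
\end{lemma}

Finally, we state the case of the transformation theorem needed in the appendix. A harmonic map $F:B_r(p)\to\R^N$ is \emph{$\delta$-splitting} if $|\nabla F^\alpha|\le1+\delta$ and the mean of $|\spa{\nabla F^\alpha,\nabla F^\beta}-\delta^{\alpha\beta}|$ over $B_r(p)$ is at most $\delta$, for all $\alpha,\beta$.

\begin{theorem}[Transformation Theorem \cite{CJN21,HH22}]\label{TransThm}
Given $N$ and $\epsilon>0$, there is $\delta>0$ with the following property. Let $M$ be a complete $N$-manifold with nonnegative Ricci curvature, such that $d_{GH}(B_r(p),B_r(0^N))\le\delta r$ for all $r\le R$. If $F:(B_R(p),p)\to(\R^N,0)$ is $\delta$-splitting, then for each $r\le R$ there is a lower triangular matrix $T_r$ such that $T_rF$ is $\epsilon$-splitting on $B_r(p)$.
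\end{theorem}

\section{Proof of Theorems \ref{MainThm} and \ref{Realization}}\label{ProofMain}

We begin with the form of the metric. Let $\Omega\subset\C^d$ be a domain and $m\ge2$. Suppose we are given a smooth function $V(\mu,z)$ on $[0,\infty)\times\Omega$ and a smooth family of K\"ahler metrics $\omega_\mu$ on $\Omega$, $\mu\ge0$, satisfying
\begin{equation}\label{Data}
V_\mu>0,\qquad\frac{\partial\omega_\mu}{\partial\mu}=-(\ddb)_zV.
\end{equation}
Here $V_\mu=\partial V/\partial\mu$, and an operator with subscript $z$ acts with $\mu$ fixed. The equation
$$|y|^2=\mu e^{V(\mu,z)}$$
defines $\mu$ as a smooth function of $(y,z)\in M:=\C^m\times\Omega$. In this way, every function of $(\mu,z)$ becomes a function on $M$. Put
$$s=\log\mu,\qquad\tau=\log|y|^2=s+V,\qquad W=1+\mu V_\mu,\qquad\FS=\ddb\tau.$$
For a real function $f(\mu,z)$, define on $\{y\ne0\}$ the Hermitian form
$$Hf:=f_{ss}\,\partial s\,\overline{\partial s}+\partial_zf_s\,\overline{\partial s}+\partial s\,\overline{\partial_zf_s}+(\ddb)_zf+f_s\,\FS.$$

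\begin{remark}\label{Formal}
Since $W\partial s=\partial\tau-\partial_zV$, the forms $\partial s,dz_1,\ldots,dz_d$ together with a coframe of $\C P^{m-1}$ form a coframe of $M$. The coefficients of $Hf$ in this coframe are those of the Levi form of $f(|v|^2,z)$, $v\in\C^m$, in the corresponding coframe containing $\partial\log|v|^2$. Hence inequalities between forms $Hf$ can be checked on these Levi forms, and they do not depend on $m$.
\end{remark}

\begin{lemma}\label{MetricLemma}
The form
\begin{equation}\label{Metric}
\omega=\omega_\mu+\frac W\mu\,\partial\mu\,\overline{\partial\mu}+\mu\,\FS
\end{equation}
extends to a K\"ahler metric on $M$. Put $X:=\ddb V$. Then on $\{y\neq0\}$,
\begin{equation}\label{Chain}
X=\frac{HV}{W},\qquad\ddb f=Hf-f_sX,
\end{equation}
and, with $\varrho:=1-W^{-1}\in[0,1)$,
\begin{equation}\label{RicciBound}
\Ric(\omega)\ge(m-\varrho)X+\varrho\,\ddb\log V_\mu-\ddb\log\det\omega_\mu.
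\end{equation}
\end{lemma}

\begin{proof}
Let $P(\mu,z)=\int_0^\mu V(t,z)\,dt$ and $U=\mu+\mu V-P$. Then $\partial U=\mu\,\partial\tau-\partial_zP$, so
$$\ddb U=\mu\,\FS+(\partial\tau-\partial_zV)\,\overline{\partial\mu}-(\ddb)_zP.$$
By (\ref{Data}), $\omega_\mu=\omega_0-(\ddb)_zP$. Therefore $\omega=\omega_0+\ddb U$, which is smooth and closed on $M$. It is positive on $\{y\ne0\}$ by (\ref{Metric}). It is positive along $\{y=0\}$ because $U=e^{-V(0,z)}|y|^2+O(|y|^4)$.

Since $\ddb s=\FS-X$, the chain rule gives the second identity in (\ref{Chain}). The first one is its special case $f=V$.

Modulo $dz$, the middle term of (\ref{Metric}) is $\mu W^{-1}\partial\tau\,\overline{\partial\tau}$, while $\ddb|y|^2=e^\tau(\partial\tau\,\overline{\partial\tau}+\FS)$. Hence, in the coordinates $(y,z)$,
$$\det\omega=\mu^me^{-m\tau}W^{-1}\det\omega_\mu=e^{-mV}W^{-1}\det\omega_\mu,$$
and
$$\Ric(\omega)=mX+\ddb\log W-\ddb\log\det\omega_\mu.$$
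Finally, $\log W=\log(1+e^{s+\log V_\mu})$ is a convex function of $s+\log V_\mu$, with derivative $\varrho$. Thus $\ddb\log W\ge\varrho\,(\FS-X+\ddb\log V_\mu)$, and (\ref{RicciBound}) follows.
\end{proof}

So it is enough to find $V$ for which the last two terms in (\ref{RicciBound}) are bounded by a multiple of $X>0$, independently of $m$.

Fix an $(a,b)$-transformation sequence with basin $\Omega$. Until the end of the proof of Theorem \ref{Realization}, constants depend only on $d,a,b$ and the number of derivatives taken. Put
$$\lambda:=b^{-1/2}>1,\qquad N_j(\mu,z):=\lambda^{-j}\mu+|F_j(z)|^2.$$
The injective map $F_{j+1}\circ F_j^{-1}$ sends the unit ball onto a set containing the ball of radius $a$. Together with Definition \ref{DefSeq}, this gives
\begin{equation}\label{Nj}
N_{j+1}\ge a^2\min(N_j,1),\qquad N_{j+1}\le\lambda^{-1}N_j\ \text{ where }|F_j|\le1.
\end{equation}
Hence the sets $\{N_j<\frac12\}$ increase and exhaust $[0,\infty)\times\Omega$. Let
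$$A_0:=\{N_0<\tfrac12\},\qquad A_j:=\{N_j<\tfrac12\le N_{j-1}\},\quad j\ge1.$$
For $j\ge1$ we have $N_j\ge a^2/2$ on $A_j$. We call $(\lambda^{-j}\mu,F_j)$ the \emph{$j$-th coordinates}, and put $g_j:=HN_j>0$. A function or a form is \emph{controlled on $A_j$} if, in the $j$-th coordinates, it is bounded on $A_j$ together with each of its derivatives, uniformly in $j$. By Remark \ref{Formal},
\begin{equation}\label{Controlled}
-Cg_j\le Hf\le Cg_j\quad\text{and}\quad|f_s|\le C,\qquad\text{if $f$ is controlled on }A_j.
\end{equation}

We need two facts about the maps $F_i\circ F_j^{-1}$, $i\ge j$, on the ball $\{|z|^2\le\frac12\}$.
\begin{enumerate}
\item[(T1)] Each of their derivatives is $O(b^{i-j})$. This is the Cauchy estimate.
\item[(T2)] For fixed $J$ and $i\le j+J$, their differentials have uniformly bounded inverses. Indeed, their Jacobian determinants form a normal family of nowhere vanishing functions on the unit ball, with modulus at least $a^{Jd}$ at $0$. By Hurwitz's theorem, these are bounded away from zero on compact subsets.
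\end{enumerate}

\begin{lemma}\label{VLemma}
There is a smooth function $V$ on $[0,\infty)\times\Omega$ with $V_\mu\ge1$, such that on each $A_j$,
$$V>\lambda^j,\qquad HV\ge c\lambda^jg_j,\qquad\lambda^{-j}V\text{ is controlled}.$$
\end{lemma}

\begin{proof}
Choose $L>1$ so large that
\begin{equation}\label{L}
\lambda\big(L-1+\log(a^2/2)\big)>L+2.
\end{equation}
On $\{N_i<1\}$, define
$$V_0:=L+N_0,\qquad V_i:=\lambda^i(L+N_i+\log N_i),\quad i\ge1.$$
At each point, let $V$ be the regularized maximum of the functions $V_i$ defined there, with $\eta_i=\lambda^i$. We check that this is locally a regularized maximum of boundedly many smooth functions.

Where $\frac12\le N_i<1$, (\ref{Nj}) and (\ref{L}) give $V_i+\eta_i<V_{i+1}-\eta_{i+1}$. So $V_i$ can be omitted there, and in particular near the boundary of its domain. On $A_j$ we have $V_j-\eta_j>0$. On the other hand, $V_i+\eta_i<0$ if $i\ge1$ and $N_i<e^{-L-2}$. By (\ref{Nj}), there is a constant $J$ such that the last inequality holds on $\{N_j<\frac12\}$ for all $i>j+J$. Thus, near a point of $A_j$, the function $V$ is the regularized maximum of $V_j$ and of those $V_i$, $j<i\le j+J$, for which $N_i\ge e^{-L-2}$ at that point.

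For each of these terms, $\lambda^{-j}V_i$ and its derivatives in the $j$-th coordinates are bounded at the point, by (T1). Moreover $(V_i)_\mu\ge1$. The function $\log(\lambda^{-i}|v|^2+|F_i|^2)$ is plurisubharmonic, so Remark \ref{Formal} and (T2) give $HV_i\ge\lambda^ig_i\ge c\lambda^jg_j$. All assertions now follow from Lemma \ref{RegMax}.
\end{proof}

\begin{lemma}\label{SliceLemma}
The integral
$$\omega_\mu:=\int_\mu^\infty(\ddb)_zV(t,z)\,dt$$
defines a smooth family of K\"ahler metrics on $\Omega$ satisfying (\ref{Data}). On $A_j$, the form $\lambda^{-2j}\omega_\mu$ is controlled, and $\omega_\mu\ge c\lambda^{2j}\,\ddb|F_j|^2$.
\end{lemma}

\begin{proof}
Let $(\mu,z)\in A_j$. For $t\ge\mu$, the point $(t,z)$ lies in some $A_i$ with $i\ge j$, and then $t<\lambda^i$. At such a point, $\lambda^{-i}(\ddb)_zV$ is a $(1,1)$-form which is controlled in the $i$-th coordinates. Passing to the $j$-th coordinates introduces two factors of the differential of $F_i\circ F_j^{-1}$. By (T1), the integrand and each of its derivatives with respect to $F_j$ are therefore $O(\lambda^ib^{2(i-j)})$. Their integrals are bounded by
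$$C\sum_{i\ge j}\lambda^{2i}b^{2(i-j)}=C\lambda^{2j}\sum_{i\ge j}b^{i-j}\le C\lambda^{2j}.$$
So the integral converges locally uniformly with all derivatives, each $\omega_\mu$ is closed, and (\ref{Data}) holds. Derivatives involving $\lambda^{-j}\mu$ are bounded by (\ref{Data}) and Lemma \ref{VLemma}.

The integrand is positive. If $t\in[\mu,\mu+\lambda^j]$, then $N_j(t,z)<\frac32$, so by (\ref{Nj}) we have $(t,z)\in A_i$ with $j\le i\le j+C$. By Lemma \ref{VLemma} and (T2), the integrand is at least $c\lambda^j\,\ddb|F_j|^2$ on this interval. This proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Realization}]
Apply Lemma \ref{MetricLemma} to the above $V$ and $\omega_\mu$. On $A_j$ we have $1\le V_\mu\le C$, hence $W\le C\lambda^j$. By (\ref{Chain}) and Lemma \ref{VLemma},
$$X\ge cg_j.$$
We compute $\det\omega_\mu$ in the coordinates $F_j$, which does not affect $\ddb\log\det\omega_\mu$. By Lemmas \ref{VLemma} and \ref{SliceLemma}, both $\log V_\mu$ and $\log\det(\lambda^{-2j}\omega_\mu)$ are controlled on $A_j$. By (\ref{Chain}) and (\ref{Controlled}), their Levi forms on $M$ lie between $-C_1X$ and $C_1X$, where $C_1$ is independent of $j$ and $m$. So (\ref{RicciBound}) yields
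$$\Ric(\omega)\ge(m-1-2C_1)X.$$
By continuity this also holds along $\{y=0\}$. The form $X$ is positive there too, since
$$V=V(0,z)+V_\mu(0,z)e^{-V(0,z)}|y|^2+O(|y|^4),$$
and $V(0,\cdot)$ is strictly plurisubharmonic by Lemma \ref{VLemma}. Thus $\Ric(\omega)>0$ for $m>1+2C_1$.

Since $W/\mu\ge V_\mu\ge1$, we have on $A_j$,
$$\partial V\,\overline{\partial V}\le C\big(\partial\mu\,\overline{\partial\mu}+\lambda^{2j}\,\ddb|F_j|^2\big)\le C\omega.$$
So $V$ is Lipschitz on $(M,\omega)$. It is also proper, because $V>\lambda^j$ on $A_j$ and each $\{N_j<\frac12\}$ is relatively compact in $M$. Hence $\omega$ is complete. Finally, if a point of $B_r(0)$ lies over $A_j$, then $\lambda^j<V\le C(1+r)$, and its $z$-component lies in $\Omega_j$. This proves the last assertion.
\end{proof}

It remains to choose the transformation sequence. Consider the H\'enon automorphism
$$h(z,w)=(z^2+w,z)$$
of $\C^2$, and write $\|(z,w)\|_+=\max(1,|z|,|w|)$. The next lemma is standard \cite{BS91}; we include its short proof.

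\begin{lemma}\label{Green}
The limit $G:=\lim_{k\to\infty}2^{-k}\log(2\|h^k\|_+)$ is a plurisubharmonic function on $\C^2$, with
\begin{equation}\label{GreenBound}
0\le G\le2^{-k}\log(2\|h^k\|_+)\le\log(2\|\cdot\|_+)\quad\text{for all }k\ge0.
\end{equation}
It is unbounded, the set $\{G>0\}$ is open, and $G$ is pluriharmonic on this set.
\end{lemma}

\begin{proof}
Since $2\|h(q)\|_+\le(2\|q\|_+)^2$, the plurisubharmonic functions in the limit decrease with $k$. This gives the first assertion and (\ref{GreenBound}). Clearly $G\circ h=2G$.

Write $h^k=(z_k,w_k)$, so that $w_{k+1}=z_k$. The open set $E=\{|z|>\max(|w|,3)\}$ satisfies $h(E)\subset E$, and $|z_{k+1}z_k^{-2}-1|<\frac13$ on $E$. Hence the pluriharmonic functions $2^{-k}\log|z_k|$ converge uniformly on $E$ to $G$, and $G\ge\log|z|-\log\frac32>0$ there. If an orbit never enters $E$, then $|z_{k+1}|\le\max(|z_k|,3)$ for all $k$, so the orbit is bounded and $G=0$ on it. Thus $\{G>0\}=\bigcup_kh^{-k}(E)$, and the lemma follows.
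\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Choose $\epsilon\in(0,1)$ such that
\begin{equation}\label{Eps}
1+\frac\epsilon2\le(2+\epsilon)^\theta.
\end{equation}
Let $D_{s,t}(z,w)=(e^{-s}z,e^{-t}w)$. The construction relies on the identity
\begin{equation}\label{Commute}
h\circ D_{s,2s}=D_{2s,s}\circ h.
\end{equation}
Define $s_0=1$, $j_0=0$, and
$$l_k=\lceil\epsilon s_k\rceil,\qquad t_k=2+\frac{3s_k+2}{l_k},\qquad s_{k+1}=2s_k+2+l_k,\qquad j_{k+1}=j_k+1+l_k.$$
Then $2\le t_k\le2+5/\epsilon$. Since $(2+\epsilon)s_k\le s_{k+1}\le(2+\epsilon)s_k+3$, we get
\begin{equation}\label{Sizes}
(2+\epsilon)^k\le s_k\le4(2+\epsilon)^k,\qquad j_{k+1}\ge\epsilon(2+\epsilon)^k.
\end{equation}
Put $F_0=D_{1,2}$, and
$$F_{j+1}=\begin{cases}e^{-2}\,h\circ F_j,&\text{if }j=j_k,\\ D_{1,t_k}\circ F_j,&\text{if }j_k<j<j_{k+1}.\end{cases}$$
For $|q|\le1$ we have $\frac12|q|\le|h(q)|\le2|q|$. So this is an $(a,b)$-transformation sequence, with $a=e^{-2-5/\epsilon}$ and $b=e^{-1}$.

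We claim that
\begin{equation}\label{Fjk}
F_{j_k}=D_{s_k,2s_k}\circ h^k.
\end{equation}
This holds for $k=0$. If it holds for $k$, then $F_{j_k+1}=D_{2s_k+2,s_k+2}\circ h^{k+1}$ by (\ref{Commute}). The next $l_k$ steps change the two subscripts into $2s_k+2+l_k=s_{k+1}$ and $s_k+2+l_kt_k=2s_{k+1}$. This proves the claim.

For fixed $q\in\C^2$, (\ref{GreenBound}) gives $\log\|h^k(q)\|_+=O(2^k)$, which is $o(s_k)$ by (\ref{Sizes}). Hence $F_{j_k}(q)\to0$, and the basin is all of $\C^2$. For $n\ge n(\theta):=m_0(2,a,b)+2$, Theorem \ref{Realization} therefore provides a complete K\"ahler metric with positive Ricci curvature on $\C^n=\C^{n-2}\times\C^2$.

By (\ref{Fjk}), $\|h^k\|_+\le e^{2s_k}$ on $\Omega_{j_k}$. Combining this with (\ref{GreenBound}), (\ref{Sizes}) and (\ref{Eps}), we find
$$\sup_{\Omega_{j_k}}G\le2^{-k}(2s_k+\log2)\le9\Big(1+\frac\epsilon2\Big)^k\le9(2+\epsilon)^{k\theta}.$$
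Given $j\ge1$, choose $k$ with $j_{k-1}<j\le j_k$. Then $(2+\epsilon)^k\le Cj$ by (\ref{Sizes}), so $\sup_{\Omega_j}G\le Cj^\theta$. Regard $G$ as a function on $\C^{n-2}\times\C^2$. The last assertion of Theorem \ref{Realization} gives
$$\sup_{B_r(0)}G\le C(\log(2+r))^\theta.$$

Finally, let $\chi$ be a smooth convex function with $\chi(t)=0$ for $t\le1$, $0\le\chi'\le1$, and $\chi'(t)=1$ for large $t$. Then $u:=\chi(G)$ is plurisubharmonic and unbounded, and $0\le u\le G$. It is smooth on each of the open sets $\{G>0\}$ and $\{G<1\}$, which cover $\C^n$.
\end{proof}

\section{Proof of Theorem \ref{Surface}}\label{ProofSurface}

In this section, $(M,\omega)$ is a complete K\"ahler surface with nonnegative Ricci curvature, and $B_r=B_r(p)$. The main step is the following estimate of Skoda type. Geodesic balls need not be pseudoconvex, so we solve the $\db$-equation only approximately. The dimension is used in Step 3 of the proof.

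\begin{lemma}\label{Skoda}
There are universal constants $\delta,t_0>0$ with the following property. If $u\le0$ is a bounded plurisubharmonic function on $B_{5R}$, and the mean of $|u|$ over $B_{5R}$ is at most $\delta$, then
$$\vol(B_R\cap\{u<-T\})\le e^{-T}\vol(B_{5R})\quad\text{for all }T>t_0.$$
\end{lemma}

\begin{proof}
Scale so that $R=1$, and divide the measure by a constant so that $\vol(B_5)=1$. We will choose a large constant $A$, then a large $t_0$, and then a small $\delta$. Constants $C$ are independent of these three.

Let $u_i$ be given by Theorem \ref{Approx}. For large $i$ we have $u\le u_i\le\delta$ on $\overline{B_4}$, and it suffices to prove the conclusion for $u_i-\delta$. So we assume that $u$ is smooth near $\overline{B_4}$, and that on this set
$$u\le0,\qquad\ddb u\ge-\frac{\omega}{1+A},\qquad\int_{B_4}|u|\le2\delta.$$
Test $\Delta u\ge-C$ against $\zeta^2/(1-u)$, where $\zeta$ is a Lipschitz cutoff function. This gives
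\begin{equation}\label{Cacc}
\int_{B_3}\frac{|\nabla u|^2}{(1-u)^2}\le C.
\end{equation}
Put $w(t)=e^t(1+t)^A$ and $\psi=u-A\log(1-u)$. Then
\begin{equation}\label{Psi}
e^{-\psi}=w(-u)\ge1,\qquad\ddb\psi\ge A\,\frac{\partial u\,\overline{\partial u}}{(1-u)^2}-\omega.
\end{equation}
For $t\ge t_0$, define
$$I(t):=\int_{B_{1+1/t}\cap\{u<-t\}}\min\big(w(-u),w(2t)\big).$$
We claim that
\begin{equation}\label{Induction}
I(t)\le t^{-15}\quad\text{implies}\quad I(2t)\le(2t)^{-15}.
\end{equation}
This proves the lemma. Indeed, $I(t_0)\le2\delta w(2t_0)\le t_0^{-15}$ if $\delta$ is small. For $T>t_0$, choose $t=2^kt_0$ with $t<T\le2t$. Then $\vol(B_1\cap\{u<-T\})\le I(t)/w(T)\le e^{-T}$.

From now on, assume $I(t)\le t^{-15}$.

\emph{Step 1: an almost holomorphic function.} Fix a smooth $\gamma:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
$$g=\gamma(-u/t),\qquad B'=B_{1+3/(4t)},\qquad\rho=t^3\,d(\cdot,B').$$
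The form $\db g$ vanishes outside $S=\{-2t<u<-t\}$, and $\rho\ge t^2/4$ outside $B_{1+1/t}$. Let $\|\cdot\|$, $(\cdot,\cdot)$ and $\db^*$ refer to $L^2(B_3,e^{-\psi-\rho})$, with the maximal extension of $\db$. Define
$$f=(1+t^{-6}\db^*\db)^{-1}g,\qquad\alpha=t^{-6}\db f.$$
Then $\db\alpha=0$ and $\db^*\alpha=g-f$. Hence
\begin{equation}\label{J}
J:=\|g-f\|^2+t^6\|\alpha\|^2=(\db g,\alpha).
\end{equation}

\emph{Step 2: the estimate of $J$.} Let $\zeta$ be a Lipschitz cutoff function supported in $B_3$ and equal to $1$ on $B_2$. Put $\beta=\zeta e^{-\rho/2}\alpha$. This form has compact support, and belongs to $W^{1,2}$ by ellipticity. Write $\db^*_\psi$ for the formal adjoint with weight $e^{-\psi}$. The Bochner-Kodaira identity reads
\begin{equation}\label{BK}
\int\Big(|\bar\nabla\beta|^2+(\Ric+\ddb\psi)(\beta,\beta)\Big)e^{-\psi}=\int\big(|\db\beta|^2+|\db^*_\psi\beta|^2\big)e^{-\psi}.
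\end{equation}
Since $|\nabla\rho|\le t^3$, the right side is at most $CJ$. By (\ref{Psi}),
\begin{equation}\label{Basic}
\int\Big(|\bar\nabla\beta|^2+\Ric(\beta,\beta)+A\,\frac{|\spa{\db u,\beta}|^2}{(1-u)^2}\Big)e^{-\psi}\le CJ,
\end{equation}
and all three terms are nonnegative.

We split the last integral in (\ref{J}) into its parts over $B_2$ and $B_3\setminus B_2$. On $S$, the form $\db g$ is $\db u$ times a function of size at most $C/(1-u)$. Apply the Cauchy-Schwarz inequality, with (\ref{Basic}) for the first part and (\ref{Cacc}) for the second. We get
$$J\le C\Big(\frac1A\int_{S\cap B_2}e^{-\psi-\rho}\Big)^{1/2}J^{1/2}+C\big(w(2t)e^{-t^2/4}\big)^{1/2}J^{1/2}.$$
The integral over $S\cap B_2$ is at most $I(t)+w(2t)e^{-t^2/4}$. So if $t_0$ is large in terms of $A$,
\begin{equation}\label{JBound}
J\le\frac CA\,t^{-15}.
\end{equation}

\emph{Step 3: $f$ is small outside a very small set.} Use (\ref{BK}) with the weight $0$ in place of $\psi$. By (\ref{Basic}) and $e^{-\psi}\ge1$, we obtain $\int|\db_0^*\beta|^2\le CJ$. On $B'$ we have $\beta=t^{-6}\db f$, and $\db_0^*\db f$ is a constant multiple of $\Delta f$. Therefore
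$$\int_{B'}|\Delta f|^2\le Ct^{12}J\le Ct^{-3},\qquad\int_{B'}|f|^2\le2J+2I(t)\le Ct^{-15}.$$
By Caccioppoli's inequality, the integral of $|\nabla f|^2$ over $B_{1+5/(8t)}$ is at most
$$C\int_{B'}\big(t^2|f|^2+t^{-2}|\Delta f|^2\big)\le Ct^{-5}.$$
Take $\eta$ from Lemma \ref{Standard} (3), supported in $B_{1+5/(8t)}$ and equal to $1$ on $B_{1+1/(2t)}$. The compactly supported function $q=\eta f$ satisfies
$$\|q\|_{L^2}+\|\Delta q\|_{L^2}\le Ct^{-3/2}.$$
Since the real dimension is $4$, volume comparison gives $\vol(B_{\sqrt s}(x))\ge cs^2$ for $x\in B_2$ and $s\le1$. Put $\sigma=e^{-4t}$. By Lemma \ref{Standard} (2), on $B_2$,
$$|P_\sigma q|\le|P_1q|+\int_\sigma^1|P_s\Delta q|\,ds\le Ct^{-3/2}\Big(1+\int_\sigma^1\frac{ds}s\Big)\le Ct^{-1/2}\le\frac14.$$
Also $\|q-P_\sigma q\|_{L^2}\le\sigma\|\Delta q\|_{L^2}\le\sigma/4$. By Chebyshev's inequality,
\begin{equation}\label{Exceptional}
\vol\big(B_{1+1/(2t)}\cap\{|f|>\tfrac12\}\big)\le e^{-8t}.
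\end{equation}

On $B_{1+1/(2t)}\cap\{u<-2t\}$ we have $g=1$ and $\rho=0$. At the points of this set where $|f|\le\frac12$, we have $|g-f|\ge\frac12$. So (\ref{J}), (\ref{JBound}) and (\ref{Exceptional}) imply
$$I(2t)\le4J+w(4t)e^{-8t}\le\frac{C}{A}\,t^{-15}+(1+4t)^Ae^{-4t}.$$
Choosing first $A$ and then $t_0$ large gives (\ref{Induction}).
\end{proof}

We can now show that each dyadic scale contributes a definite amount to the growth.

\begin{proof}[Proof of Theorem \ref{Surface}]
After a scaling, $u$ is nonconstant on $B_1$. Put $S(r)=\sup_{B_r}u$. Replacing $u$ by $\max(u,S(1)-1)$ does not change $S(r)$ for $r\ge1$, so we may assume that $u$ is locally bounded. By the maximum principle, $S$ is strictly increasing on $[1,\infty)$.

Let $r\ge5$. By Lemma \ref{Standard} (1), the mean of $S(2r)-u$ over $B_r$ is at most $C_0(S(2r)-S(r))$, with $C_0$ universal. So Lemma \ref{Skoda} applies, with $R=r/5$, to
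$$\tilde u=\frac{\delta\,(u-S(2r))}{C_0\,(S(2r)-S(r))}.$$
Since $\vol(B_1)\ge r^{-4}\vol(B_r)$, it gives $\sup_{B_1}\tilde u\ge-\max(t_0,4\log r)$. In other words,
$$S(2r)-S(1)\le C\log r\,\big(S(2r)-S(r)\big)$$
with a universal $C$. Thus the positive numbers $x_k=S(2^k)-S(1)$ satisfy $x_{k+1}\ge(1+\theta_0/k)x_k$ for $k\ge3$, where $\theta_0=(C\log2)^{-1}$. Hence $x_k\ge ck^{\theta_0}$, and the theorem follows from the monotonicity of $S$.
\end{proof}

\section{appendix}

\subsection{Proof of Proposition \ref{AlmostMax}}
Lifting $u$ to the universal cover does not change $S(r)=\sup_{B_r(p)}u$, so we assume that $M$ is simply connected. We write $\Psi$ for quantities which tend to $0$ with $\delta$, for fixed $n$. By \cite{CC96}, every $B_r(p)$ is $\Psi r$-close to a Euclidean ball.

For each large $R$, the chart theorem of Liu-Sz\'ekelyhidi \cite{LS22} provides a holomorphic chart $F:(B_{2R}(p),p)\to(\C^n,0)$ which is a $\Psi R$-Gromov-Hausdorff approximation to its image. Being harmonic, $F$ is $\Psi$-splitting on $B_R(p)$. By Theorem \ref{TransThm}, there is a real matrix $T$ such that $TF$ is $\Psi$-splitting on $B_8(p)$.

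Let $Q$ be the mean over $B_8(p)$ of the Gram matrix of the gradients of the $2n$ real components of $F$. Then $Q\le C(n)$, the matrix $TQT^{t}$ is $\Psi$-close to the identity, and $Q$ commutes with the complex structure. Hence $\Phi=Q^{-1/2}F$ is a holomorphic chart which differs from $TF$ by an almost orthogonal matrix. By Cheeger-Colding's theory, it is a $\Psi$-Gromov-Hausdorff approximation on $B_4(p)$. Since $\Phi$ is an open map, it follows that
$$\Phi(B_1(p))\supset B_{1/2}(0),\qquad\Phi(B_2(p))\subset B_3(0),\qquad\Phi(B_R(p))\supset B_{cR}(0),$$
where $c=c(n)$. The three circles theorem for $u\circ\Phi^{-1}$ gives
$$S(2)\le S(1)+\frac{\log6}{\log(2cR)}\big(S(R)-S(1)\big).$$
Letting $R\to\infty$, we get $S(2)=S(1)$, so $u$ is constant on $B_2(p)$. The hypotheses are invariant under scaling. Hence $u$ is constant on every ball. \qed

\end{document}
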